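\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,geometry,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\pb}{{\bar{\mathfrak p}}}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\ri}{\mathrm i}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
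\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\oL}{L}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Central operators and $p$-adic L-functions]{Central operators and $p$-adic L-functions over big ordinary Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loeffler has conjectured that $p$-adic L-functions exist over deformation spaces that are larger than eigenvarieties. We construct such functions for definite unitary groups of arbitrary rank $n$, twisted by Hecke characters of large weight. The base is the big $P$-ordinary Hecke algebra, for any parabolic subgroup $P$ of $\GL_n(\Q_p)$ with blocks of size at most two. If $r$ blocks have size two, its components have at least $n+r$ variables, against $n$ for Hida families. The interpolation formula is explicit and holds at all critical classical points, with arbitrary weight and arbitrary ramification at $p$. No hypothesis on residual representations is made. We first realize the L-values as the eigenvalues of bounded operators on completed cohomology, and then prove that these operators lie in the normalization of the Hecke algebra.
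\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most $p$-adic L-functions of several variables live on Hida families or on eigenvarieties, where the local Galois representation at $p$ comes with a full flag. The interpolation problem requires much less, namely a single Panchishkin subrepresentation. Loeffler \cite[Section 2]{Lo23} formulates the conjecture that a $p$-adic L-function exists over every family with such a subrepresentation, and proposes the big parabolic eigenvarieties as parameter spaces.

Loeffler proves the conjecture for an ordinary family of modular forms tensored with a universal deformation of rank two. The proof uses a modular form whose $q$-expansion has coefficients in the big Hecke algebra. No such form is available in higher rank, and the integral representations do not express an L-value in terms of Hecke operators.

In this paper we treat definite unitary groups in two steps. We show that the critical values are the eigenvalues of a measure with values in endomorphisms of completed cohomology. We then show that, on the $P$-ordinary part, every endomorphism of this kind is a function on the normalized spectrum of the Hecke algebra. The first step needs no ordinarity. The second uses the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$, and it is for this reason that the blocks of $P$ have size at most two. The case of larger blocks, which includes the full universal deformation space when $n\geq 3$, is not settled here.

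\subsection{Notation}
Let $F\subset\C$ be an imaginary quadratic field and $p\geq 5$ a prime that splits in $F$. Fix an isomorphism $\C\cong\C_p$. It determines a prime $\p$ of $F$ above $p$, and we identify both $F_\p$ and $F_\pb$ with $\Q_p$. Let $E\subset\C_p$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\CO$. Write $\A=\R\times\A^\infty=\R\times\Q_p\times\A^{\infty p}$ for the adeles of $\Q$. Let $\psi=\otimes_v\psi_v$ be the character of $\A/\Q$ with $\psi_\infty(t)=e^{2\pi\ri t}$.

Let $V=F^n$ be the space of row vectors, with a positive definite hermitian form given by a matrix $J$, and let $G$ be its unitary group. The embeddings of $F$ into $\C$ and $F_\p$ give $G(\R)\subset\GL_n(\C)$ and $G(\Q_p)=\GL_n(\Q_p)$. Put $K:=\GL_n(\Z_p)$ and $K_m:=1+p^m\mathrm M_n(\Z_p)$.

After a change of basis, we choose a finite set $S$ of primes with $2\in S$ and $p\notin S$ such that $F$ is unramified and $J$ is unimodular outside $S$. Fix an open compact subgroup $U^p=\prod_{\ell\neq p}U_\ell$ of $G(\A^{\infty p})$ with $U_\ell=G(\Z_\ell)$ for $\ell\notin S$. For $\ell\in S$ we take $U_\ell$ so small that it is torsion free and that $-1$ is not an eigenvalue of any of its elements. Then
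\[
 X:=G(\Q)\backslash G(\A^\infty)/U^p=\bigsqcup_j x_jK
\]
is a finite union of free $K$-orbits. By weak approximation $G(\A^{\infty p})$ has dense image in $X$, and we take $x_j\in G(\A^{\infty p})$. The completed cohomology of $G$ is the Banach space $\Pi:=C(X,E)$ of continuous functions. A superscript $\circ$ indicates a unit ball.

For $\lambda=(\lambda_1\geq\dots\geq\lambda_n)\in\Z^n$, let $(\varrho_\lambda,V_\lambda)$ be the algebraic representation of $\GL_n$ of highest weight $\lambda$, and put $\abs\lambda:=\sum_i\lambda_i$. An irreducible automorphic representation $\pi$ of $G(\A)$ is said to have weight $\lambda$ if $\pi_\infty\cong V_\lambda^\vee$. We only consider those $\pi$ with nonzero $U^p$-fixed vectors. The locally algebraic vectors of $\Pi\otimes_E\Qpb$ form the direct sum of the $\pi$-isotypic parts $\Pi_\pi$, and $\Pi_\pi$ is a finite sum of copies of $\pi_p\otimes V_\lambda^\vee$ (see \cite[Section 3.2]{Em06}). We often extend scalars to $\Qpb$ without changing the notation.

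\subsection{The big ordinary Hecke algebra}
Let $P=LN$ be a block upper triangular parabolic subgroup of $\GL_n(\Q_p)$ whose blocks have size one or two. Write $r$ for the number of blocks of size two, and $Z_L$ for the center of $L$. Emerton's ordinary part \cite{Em10}
\[
 \Pi_P:=\Ord_P(\Pi)
\]
is an admissible unitary Banach representation of $L$, which we view as a closed subspace of $\Pi$. The ring $\End_L(\Pi_P^\circ)$ is profinite for the topology of pointwise convergence.

\begin{dfn}
(a) The big $P$-ordinary Hecke algebra $\T$ is the closed $\CO$-subalgebra of $\End_L(\Pi_P^\circ)$ generated by $Z_L$ and the spherical Hecke operators at the primes $\ell\notin S\cup\{p\}$.

\noindent (b) A classical point is a pair $(\pi,x)$, where $x:\T\to\Qpb$ is the system of eigenvalues of an eigenvector in $\Pi_P\cap\Pi_\pi$.
\end{dfn}

We will see that $\T$ is reduced and Noetherian, and that its irreducible components have dimension at least $n+r$ over $\CO$ (Proposition \ref{dimension}). Write $\widetilde\T$ for the integral closure of $\T$ in its total ring of fractions.

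\begin{dfn}
A central operator is a continuous $\CO$-linear endomorphism of $\Pi^\circ$ with the following property: for every $\pi$ whose weight satisfies $\lambda_n\geq0$, it acts on $\Pi_\pi$ by a scalar, and this scalar depends only on the local components $\pi_v$ with $v\notin S$.
\end{dfn}

The spaces $\Pi_\pi$ with $\lambda_n\geq 0$ span a dense subspace. Hence central operators commute with $G(\Q_p)$, and so they act on $\Pi_P$.

\begin{thm}[Theorem \ref{thm:center}]\label{center0}
The $\T$-subalgebra of $\End_L(\Pi_P^\circ)$ generated by the central operators is finite over $\T$, and embeds into $\widetilde\T$ as a $\T$-algebra.
\end{thm}

\subsection{$p$-adic L-functions}
Fix an ideal $\mathfrak f$ of $\CO_F$ supported above $S$, and define a profinite group
\[
 \Gamma:=F^\times\backslash\A_F^{\infty,\times}/U(\mathfrak f),\qquad
 U(\mathfrak f):=\{t\in\widehat\CO_F^\times\,:\,t\equiv1\bmod\mathfrak f,\ t_\pb=1\}.
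\]
An arithmetic character of weight $k\in\Z$ is a Hecke character $\chi$ of $F$ that is trivial on $U(\mathfrak f)$ and satisfies $\chi_\infty(z)=\bar z^k$. It yields a continuous character
\[
 \chi^\flat:\Gamma\to\C_p^\times,\qquad t\mapsto\chi(t)\,t_\pb^k.
\]
The group $\Gamma$ has dimension one. The anticyclotomic variable is already present in $\T$, through the twists of $\pi$.

\begin{dfn}
Suppose that $\pi$ has weight $\lambda$ and $\chi$ has weight $k$. The pair $(\pi,\chi)$ is said to be critical if
\begin{equation}\label{critical}
 \lambda_n\geq0\qquad\text{and}\qquad k+\lambda_n\geq n.
\end{equation}
\end{dfn}

The elliptic curve $\C/\CO_F$ has good ordinary reduction over $\CO_{\C_p}$. There is a unique isomorphism from $\widehat{\mathbb G}_m$ to its formal group that takes $e^{2\pi\ri/p^m}$ to the $\p$-primary component of $1/p^m$ for all $m$. Define $\Omega\in\C_p^\times$ by requiring that $2\pi\ri\,dz$ pulls back to $\Omega\,dt/t$. Thus $\Omega$ is $2\pi\ri$ times the ratio of the $p$-adic and complex CM periods. For a critical pair put
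\begin{equation}\label{value}
 \CL(\pi,\chi):=\Omega^{nk+2\abs\lambda}\cdot
 \prod_{i=1}^n\frac{\Gamma(k+\lambda_i-i+1)}{(-2\pi\ri)^{k+\lambda_i-i+1}}\cdot
 \left.\frac{\oL^{S,p}(s,\pi\times\chi)}{\gamma(s,\pi_p^\vee\otimes\chi_\pb,\psi_p^{-1})}\right|_{s=\frac{1-n}2}.
\end{equation}
Here $\oL^{S,p}$ is the standard L-function with the factors at $\infty$, $S$ and $p$ removed, and $\gamma$ is the local factor of \cite{GJ72}. We will see that the last quotient is holomorphic at $s=\frac{1-n}2$.

For a profinite $\CO$-algebra $A$ write
\[
 \Lambda(A):=\varprojlim\,(A/\mathfrak a)\otimes_\CO\CO_{\C_p}[\Gamma/\Gamma'],
\]
where $\mathfrak a$ and $\Gamma'$ run over the open ideals and the open subgroups. Its elements can be evaluated at a pair consisting of a continuous homomorphism $A\to\Qpb$ and a continuous character of $\Gamma$. Our main result is the following.

\begin{thm}[Theorem \ref{thm:main}]\label{main0}
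There is an element $\mathscr L\in\Lambda(\widetilde\T)$ with the following property. For every classical point $(\pi,x)$ with $\lambda_n\geq0$, there is a point $\tilde x$ of $\widetilde\T$ above $x$ such that
\[
 \mathscr L(\tilde x,\chi^\flat)=\CL(\pi,\chi)
\]
for all arithmetic characters $\chi$ for which $(\pi,\chi)$ is critical.
\end{thm}

The point $\tilde x$ is of course unique if $\Spec\T$ is normal at $x$. The theorem implies congruences between L-values of forms of different weights, levels and slopes.

\begin{cor}\label{congruence}
There is a non-zero-divisor $c\in\T$ such that
\[
 \abs{x(c)}_p\cdot\abs{\CL(\pi,\chi)-\CL(\pi',\chi)}_p\leq\sup_{t\in\T}\abs{x(t)-x'(t)}_p
\]
for all classical points $(\pi,x)$, $(\pi',x')$ and all $\chi$ such that $(\pi,\chi)$ and $(\pi',\chi)$ are critical.
\end{cor}

\begin{rmk}
Let $\rho_\pi$ be the Galois representation of $\pi$, normalized as in Section \ref{sec:galois}. The L-value in \eqref{value} is the value at $0$ of the L-function of $\Ind_F^\Q(\rho_\pi\otimes\chi^\flat)$. Locally at $p$ this representation is the sum of two pieces of rank $n$. The inequalities \eqref{critical} say exactly that the piece at $\pb$ has Hodge--Tate weights $\geq1$ and the piece at $\p$ has Hodge--Tate weights $\leq0$. This is the Panchishkin condition of \cite{Lo23}. Theorem \ref{main0} therefore gives Loeffler's conjecture for these families at all of their classical points, with the Euler factors at $S$ removed. We do not discuss whether every de Rham point is classical.
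\end{rmk}

\subsection{Historical remarks}
For $n=1$, Theorem \ref{main0} is due to Katz \cite{Ka78}. For $n=2$ and $r=1$ it is a variant of the theorem of Loeffler \cite{Lo23} in which the dominant form has complex multiplication; see also \cite[Appendix B]{BL20}, \cite{HL24}, and the conditional finite slope analogue in \cite{Gu25}. For general $n$, Eischen and Wan \cite{EW16} treat a fixed $\pi$ that is unramified at $p$. Eischen, Harris, Li and Skinner \cite{EHLS20} treat Hida families, which is the case $r=0$, for unitary groups of any signature. Marcil \cite{Ma24} studies $P$-ordinary families for any $P$, in which the type at $p$ varies only through characters of $L$.

Theorem \ref{main0} goes beyond these works in the following respects.
\begin{itemize}
\item The whole local Galois representation of each block varies. For $n=2r$ this gives at least $3r$ variables besides $\Gamma$. Hida families have $2r$ variables, and families of fixed type have $r$.
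\item The global representation need not have a tensor factor of rank two.
\item One function interpolates at crystalline, special and supercuspidal points, in all weights, and on both sides of the center of the functional equation.
\end{itemize}

The tools have the following origins. The Eisenstein measure of Section \ref{sec:eis} is a form of the measure of Eischen \cite{Ei14}. The Siegel sections at $p$, and their evaluation by the Godement--Jacquet functional equation, follow \cite{EHLS20}. The archimedean integrals are known for all signatures \cite{EL24}. We give these calculations because we need them for all vectors of $\pi_p\otimes V_\lambda^\vee$ at once. The comparison of the Hecke action with the action of local deformation rings, by density of crystalline vectors, goes back to Emerton \cite{Em11}, and we use it in the form given by Pan \cite{Pan22}. Under hypotheses on the residual representation, Breuil and Ding \cite{BD20} prove a local-global compatibility theorem for $\Pi_P$, together with density and dimension results. What is new here is Theorem \ref{center0} and its application to L-values.

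Sections \ref{sec:eis} and \ref{sec:doubling} construct the central operators, and do not involve $P$. Section \ref{sec:ord} studies a dense set of vectors in $\Pi_P$. Theorem \ref{center0} is proved in Section \ref{sec:center}, and Theorem \ref{main0} in Section \ref{sec:final}.

\section{The Eisenstein measure}\label{sec:eis}

In this section we attach a bounded measure on $\Gamma\times K$ to each pair of elements of $G(\A^{\infty p})$.

\subsection{The doubled group}
Let $H$ be the unitary group of $W:=V\oplus V$ with the form $\diag(J,-J)$. Its elements are $2\times2$ block matrices acting on the right. Let $P_\Delta=M_\Delta N_\Delta$ be the stabilizer of $\Delta:=\{(v,v)\}$, where $M_\Delta$ also stabilizes $\{(v,-v)\}$. The Lie algebra $\g\subset\mathrm M_n(F)$ of $G$ is identified with $N_\Delta$ by $x\mapsto n(x)$. Here
\[
 n(x):=\begin{bmatrix}1+x&x\\-x&1-x\end{bmatrix},\qquad\text{and we put}\qquad
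 w:=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad
 \xi:=\begin{bmatrix}1&0\\1&1\end{bmatrix}.
\]
We regard $w$ as an element of $H(\Q)$, and $\xi$ as an element of $H(\Q_p)=\GL_{2n}(\Q_p)$. The characters of $N_\Delta(\Q)\backslash N_\Delta(\A)$ are $n(x)\mapsto\psi(\tr\beta x)$ with $\beta\in\g(\Q)$. We use the self-dual measures on the spaces $\g(\Q_v)$. Note that $\g(\Q_p)=\mathrm M_n(\Q_p)$.

For $h\in\GL_{2n}$ define $n\times n$ matrices $A(h)$ and $B(h)$ by
\[
 [\,1\ \ 1\,]\,h=[\,A(h)\ \ B(h)\,].
\]
Then
\begin{equation}\label{rows}
 [\,1\ \ 1\,]\,wn(x)=[\,1+2x\ \ \ 2x-1\,],\qquad
 [\,1\ \ 1\,]\,wn(x)\xi^{-1}=[\,2\ \ \ 2x-1\,].
\end{equation}

\subsection{Congruences at CM points}
By a holomorphic form of weight $(a,d)$ we mean an automorphic form $\CF$ on $H(\A)$ such that
\begin{itemize}
\item $\CF(h\diag(k_1,k_2))=\det(k_1)^d\det(k_2)^{-a}\CF(h)$ for $k_1,k_2\in G(\R)$;
\item $\CF$ is killed by the lower left block of $\mathfrak{gl}_{2n}(\C)$;
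\item $\CF$ is right invariant under $N_\Delta(\Z_p)$.
\end{itemize}
For $m\in M_\Delta(\A^\infty)$ with trivial components at $S\cup\{p\}$, its Fourier coefficients are defined by
\[
 \CF(n(x)m)=\sum_{\beta\in\g(\Q)}c(\CF,\beta,m)\,e^{2\pi\ri\tr\beta(x-1/2)},\qquad x\in\g(\R).
\]

For a polynomial $Q$ on $\mathrm M_n(\C)$, let $Q(\partial)$ be the differential operator with constant coefficients such that $Q(\partial)e^{\tr\beta Z}=Q(\beta)e^{\tr\beta Z}$. Let $R_Q$ be the corresponding element of the enveloping algebra of the upper right block of $\mathfrak{gl}_{2n}(\C)$, acting on the right. For $Q$ homogeneous of degree $e$ and $g_1,g_2\in G(\A^{\infty p})$, put
\[
 [\CF,Q](g_1,g_2):=\Omega^{n(a+d)+2e}\,(2\pi\ri)^{-e}\,(R_Q\CF)(\diag(g_1,g_2)\,\xi).
\]

\begin{prp}\label{qexp}
For every finite family of holomorphic forms $\CF_\nu$ and homogeneous polynomials $Q_\nu$, of arbitrary weights and degrees,
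\[
 \Big|\sum_\nu[\CF_\nu,Q_\nu](g_1,g_2)\Big|_p\leq\sup_{\beta,m}\Big|\sum_\nu Q_\nu(\beta)\,c(\CF_\nu,\beta,m)\Big|_p.
\]
\end{prp}

\begin{proof}
This combines three known results on the Igusa tower of $H$.
\begin{itemize}
\item A holomorphic form defines a $p$-adic modular form with the same $q$-expansions. The values of a $p$-adic modular form are bounded by its $q$-expansion coefficients at any set of cusps meeting all components of the tower. These components correspond to those of the complex Shimura variety of the same level (\cite[Section 8.4]{Hi04}).
\item There is an operator $\theta_Q$ on $p$-adic modular forms that multiplies the $\beta$-th coefficient by $Q(\beta)$ (\cite{Ei12,Ei14}).
\item At an ordinary CM point, $\theta_Q\CF$ agrees with the Maass--Shimura derivative $(2\pi\ri)^{-e}R_Q\CF$, once both are written in the same frame of the Hodge bundle (\cite{Ei12}, extending \cite{Ka78}).
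\end{itemize}
It remains to match our coordinates with these statements.

The space $W$ is the rational homology of the abelian varieties being parametrized. Let $\omega^+$ and $\omega^-$ be the parts of the Hodge bundle on which $F$ acts by the inclusion in $\C$ and by its conjugate. The fiber of $\omega^+$ at $h\in H(\R)$ is spanned by the last $n$ columns of $h$. So $\CF$ is a section of $\det(\omega^+)^a\otimes\det(\omega^-)^d$, and each derivative adds a factor $\omega^+\otimes\omega^-$. We use the complex frames of $\omega^\pm$ that are $2\pi\ri$ times the frames dual to the standard basis of $\Delta$. The level structure at a point $h\in H(\A)$ is the embedding of $\mu_{p^\infty}\otimes\Delta(\Z_p)$ into the torsion subgroup given by $h_p^{-1}$.

At the cusps $m$, the space $\Delta$ is spanned by the vanishing cycles. Hence the level structure and the frames are the canonical ones on the toric part, and the $c(\CF,\beta,m)$ are the $q$-expansion coefficients. These cusps meet all components, by strong approximation for the derived group of $H$ and weak approximation for $\mathrm U(1)$.

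The abelian variety at $\diag(g_1,g_2)\xi$ is, up to prime-to-$p$ isogeny, a product of $2n$ copies of $\C/\CO_F$. The action of $F$ is the conjugate one on the first summand of $W$ and the natural one on the second. Its connected $p$-divisible group is therefore the $\pb$-part of the first summand plus the $\p$-part of the second. Now $\xi^{-1}$ takes $(v,v)$ to $(v,0)$ at $\pb$ and to $(0,v)$ at $\p$. So this point lies on the Igusa tower. By the definition of $\Omega$, its complex frames are $\Omega$ times its canonical $p$-adic frames. Thus $[\CF,Q](g_1,g_2)$ is the value of $\theta_Q\CF$ at this point, and the proposition follows.
\end{proof}

\subsection{Siegel sections and Fourier coefficients}\label{sec:sections}
Let $\chi$ be an arithmetic character of weight $k$, and $\Phi$ a locally constant function on $K$, extended by zero to $\mathrm M_n(\Q_p)$. Put
\[
 d:=\max(0,n-k),\qquad a:=k+d,\qquad\chi_s:=\chi\,\abs{\,\cdot\,}_{\A_F}^s.
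\]
Thus $a\geq n$, and $a=n$ if $d>0$. We define a section $f=\otimes_vf_v$ satisfying
\[
 f(bh)=\chi_s\big(\overline{\det(b|_\Delta)}\big)^{-1}f(h),\qquad b\in P_\Delta(\A),\ h\in H(\A),
\]
as follows.
\begin{itemize}
\item At $\infty$, let $f_\infty(h):=\det A(h)^d\det B(h)^{-a}\abs{\det B(h)}^{-2s}$.
\item At $\ell\notin S\cup\{p\}$, let $f_\ell$ be the spherical section with $f_\ell(1)=1$.
\item At $\ell\in S$, let $f_\ell$ be supported on the open set $P_\Delta(\Q_\ell)\diag(-U_\ell,1)$, with value $1$ on $\diag(-U_\ell,1)$.
\item At $p$, put $\Psi(\beta):=\Phi(\beta)\chi_\pb(\det\beta)$ and $\widehat\Psi(x):=\int\Psi(\beta)\psi_p(\tr\beta x)\,d\beta$. Let
\[
 f_p(h\xi):=\chi_{s,\pb}(\det A(h))^{-1}\,\chi_{s,\p}\big(\det h/\det A(h)\big)\,\widehat\Psi\big(A(h)^{-1}B(h)\big)
\]
if $A(h)$ is invertible, and let $f_p(h\xi):=0$ otherwise.
\end{itemize}
Let $\eta$ be the quadratic character of $F/\Q$, and put $D(s):=\prod_{j=0}^{n-1}\oL^{S,p}(-j,\chi_s|_{\A^\times}\cdot\eta^j)$. For $\mathrm{Re}(s)$ large define
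\[
 \CE_{\chi,\Phi}(h,s):=\prod_{i=1}^n\frac{\Gamma(a-i+1)}{(-2\pi\ri)^{a-i+1}}\cdot D(s)\cdot\sum_{\gamma\in P_\Delta(\Q)\backslash H(\Q)}f(\gamma h).
\]

We will use Gindikin's integrals over the cone of positive hermitian operators on $V\otimes_F\C$ (\cite[Chapter VII]{FK94}). Put $\Gamma_n(t):=(2\pi)^{n(n-1)/2}\prod_i\Gamma(t-i+1)$. If $\mathrm{Re}(t)>n-1$, the hermitian part of $y$ is positive, and $\nu_n\geq0$, then
\begin{align}
 \Gamma_n(t)^{-1}\int_{b>0}e^{-\tr by}\det(b)^{t-n}\,db&=\det(y)^{-t},\label{gin1}\\
 \Gamma_n(t)^{-1}\int_{b>0}e^{-\tr b}\varrho_\nu(b)\det(b)^{t-n}\,db&=(t)_\nu:=\prod_{i=1}^n\frac{\Gamma(t+\nu_i-i+1)}{\Gamma(t-i+1)}.\label{gin2}
\end{align}

\begin{lem}\label{fourier}
The series $\CE_{\chi,\Phi}(h,s)$ is entire in $s$. Its value $\CE_{\chi,\Phi}$ at $s=0$ is a holomorphic form of weight $(a,d)$, and
\[
 c(\CE_{\chi,\Phi},\beta,m)=\Phi(\beta)\det(\beta)^d\int_\Gamma\chi^\flat\,d\kappa_{\beta,m},
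\]
where $\kappa_{\beta,m}$ is an $\CO_{\C_p}$-valued measure that is independent of $\chi$ and $\Phi$.
\end{lem}

\begin{proof}
The function $\widehat\Psi$ is periodic under $\mathrm M_n(\Z_p)$, so $f_p$ is invariant under $N_\Delta(\Z_p)$. It is supported in the big cell $P_\Delta wN_\Delta$. Hence, at points with trivial $p$-component, every Fourier coefficient is the product of the local integrals
\[
 W_{\beta,v}(h_v)=\int_{\g(\Q_v)}f_v(wn(x)h_v)\,\psi_v(-\tr\beta x)\,dx.
\]

By \eqref{rows}, $f_p(wn(x))=\chi_\pb(2)^{-n}\widehat\Psi(x)$, so that
\begin{equation}\label{whitp}
 W_{\beta,p}(1)=\chi_\pb(2^{-n}\det\beta)\,\Phi(\beta).
\end{equation}
In particular only those $\beta$ occur that lie in $K$, and they are nonsingular.

For $\ell\in S$, the support of $f_\ell$ lies in the big cell by our choice of $U_\ell$. The function $f_\ell(wn(x))$ is supported on a fixed compact set, where it has the form $\chi_s(t(x))$ for a fixed continuous function $t$. So $W_{\beta,\ell}(1)$ is a fixed finite combination of values of $\chi_s$, with coefficients in $\Z[\ell^{\pm1/2},\mu_{\ell^\infty}]$. For $\ell\notin S\cup\{p\}$, the same is true of the product of $W_{\beta,\ell}(m_\ell)$ with the $\ell$-factor of $D(s)$, and this product is $1$ for almost all $\ell$. This is Shimura's theorem on Siegel series \cite[Theorem 13.6]{Shi97}.

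For nonsingular $\beta$ the archimedean integral is entire in $s$, and it decays fast enough for the Fourier series to converge for all $s$ (\cite{Shi82}). This gives the analytic continuation at the points under consideration, and hence everywhere by approximation. At $s=0$, by \eqref{rows},
\[
 f_\infty(wn(x))=(-1)^{na}\,2^{-nk}\det(\tfrac12-x)^{-a}\det(\tfrac12+x)^d.
\]
Put $b:=2\pi\ri\beta$. By \eqref{gin1}, the Fourier transform of $\det(\frac12-x)^{-a}$ is
\[
 (2\pi)^{n^2}\,\Gamma_n(a)^{-1}\det(b)^{a-n}e^{-\tr b/2}
\]
for $b>0$, and is zero for the other nonsingular $b$. The factor $\det(\frac12+x)^d$ acts on the transform as $\det(\frac12-\partial_b)^d$. If $d>0$ then $a=n$, and this operator fixes $e^{-\tr b/2}$. Therefore $W_{\beta,\infty}(1)$ vanishes unless $b>0$, in which case
\begin{equation}\label{whitinf}
 \prod_{i=1}^n\frac{\Gamma(a-i+1)}{(-2\pi\ri)^{a-i+1}}\cdot W_{\beta,\infty}(1)=u_n\,2^{-nk}\det(\beta)^{k+d-n}\,e^{-\pi\ri\tr\beta}.
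\end{equation}
Here $u_n$ is a fourth root of unity depending only on $n$. Suppose that an element of $M_\Delta(\R)$ acts on $\Delta$ by $\alpha$, and write $\alpha^*$ for the adjoint of $\alpha$. By a change of variables, the value of $W_{\beta,\infty}$ there is obtained by replacing $e^{-\tr b/2}$ with
\[
 \det(\alpha)^{-a}\,\overline{\det(\alpha)}^{\,-d}\,e^{-\tr(\alpha^{-1}b\,\alpha^{*-1})/2}.
\]
This is the holomorphic Whittaker function of weight $(a,d)$.

Finally, omitting the exponential, the product of \eqref{whitp} and \eqref{whitinf} is
\[
 u_n\det(\beta)^{-n}\cdot\chi_\pb^\flat(2^{-n}\det\beta)\cdot\Phi(\beta)\det(\beta)^d.
\]
Since $\det\beta\in\Z_p^\times$, and $\chi=\chi^\flat$ at the finite places away from $p$, the lemma follows.
\end{proof}

\begin{prp}\label{measure}
For $g_1,g_2\in G(\A^{\infty p})$ there is an $\CO_{\C_p}$-valued measure $\mu_{g_1,g_2}$ on $\Gamma\times K$ such that
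\[
 \int_{\Gamma\times K}\chi^\flat(t)\,Q(\beta)\det(\beta)^d\,\Phi(\beta)\,d\mu_{g_1,g_2}(t,\beta)=[\CE_{\chi,\Phi},Q](g_1,g_2)
\]
for all $\chi$ and $\Phi$ as above and all homogeneous polynomials $Q$.
\end{prp}

\begin{proof}
By Proposition \ref{qexp} and Lemma \ref{fourier}, every linear combination of the right hand sides is bounded by the supremum norm of the same combination of the integrands. The integrands span a dense subspace of $C(\Gamma\times K,\C_p)$, since arithmetic characters are stable under twisting by the finite order characters of $\Gamma$.
\end{proof}

\section{Doubling integrals and central operators}\label{sec:doubling}

In this section we use the measures $\mu_{g_1,g_2}$ as the kernel of an operator on $\Pi$, and compute its eigenvalues.

\subsection{The doubling integral}
Let $z_S\in G(\A^\infty)$ be the central element that is $-1$ at $S$ and $1$ elsewhere. For $\phi\in C(\Gamma,\C_p)$, $\varphi\in C(X,\C_p)$ and $g\in G(\A^{\infty p})$, put
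\[
 \mathcal B(\phi,\varphi,g):=\sum_j\int_{\Gamma\times K}\phi(t\cdot\det g^{-1})\,\varphi(z_Sx_j\beta^{-1})\,d\mu_{x_j,g}(t,\beta).
\]
It is clear that
\begin{equation}\label{bound}
 \abs{\mathcal B(\phi,\varphi,g)}_p\leq\|\phi\|\cdot\|\varphi\|.
\end{equation}

\begin{prp}\label{doubling}
If $(\pi,\chi)$ is critical and $\varphi\in\Pi_\pi$, then
\[
 \mathcal B(\chi^\flat,\varphi,g)=\CL(\pi,\chi)\,\varphi(g).
\]
\end{prp}

\begin{proof}
We may assume that
\[
 \varphi(y)=\langle v,\varrho_\lambda(y_p)^{-1}\varphi_0(y)\rangle,
\]
where $v\in V_\lambda^\vee$, and $\varphi_0:G(\A^\infty)\to V_\lambda$ satisfies $\varphi_0(\gamma y)=\varrho_\lambda(\gamma)\varphi_0(y)$ for $\gamma\in G(\Q)$ and generates the finite part of $\pi$. Choose $m\geq1$ such that $\varphi_0$ and $\chi_\pb\circ\det$ are invariant under $K_m$. For $u\in K/K_m$ put
\[
 \Phi_u(\beta):=1_{K_m}(\beta u),\qquad
 Q_{j,u}(\beta):=\det(\beta)^{-d}\langle v,\varrho_\lambda(\beta)\varphi_0(z_Sx_ju)\rangle.
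\]
By \eqref{critical} we have $\lambda_n\geq d$. So $Q_{j,u}$ is a polynomial, and is a matrix coefficient of $V_\nu$ with $\nu:=\lambda-(d,\dots,d)$. Since
\[
 \varphi(z_Sx_j\beta^{-1})=\sum_uQ_{j,u}(\beta)\det(\beta)^d\,\Phi_u(\beta),
\]
Proposition \ref{measure} gives
\begin{equation}\label{sum}
 \mathcal B(\chi^\flat,\varphi,g)=\chi(\det g)^{-1}\sum_{j,u}[\CE_{\chi,\Phi_u},Q_{j,u}](x_j,g).
\end{equation}
We compute the right hand side with the variable $s$ restored, first for $\mathrm{Re}(s)$ large.

As $V$ is anisotropic, the elements $\diag(\gamma,1)$ with $\gamma\in G(\Q)$ represent $P_\Delta(\Q)\backslash H(\Q)$. The upper right block of the Lie algebra kills the functions $\det A$ and $\overline{\det B}$. Hence, for a matrix coefficient $Q$ of $V_\nu$,
\begin{align*}
 (R_Qf_\infty)(\diag(\gamma,1))&=\det(\gamma)^d\,Q(\partial)\det(1+\gamma Z)^{-a-s}\big|_{Z=0}\\
 &=(-1)^{\abs\nu}(a+s)_\nu\det(\gamma)^d\,Q(\gamma),
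\end{align*}
by \eqref{gin1} and \eqref{gin2}. Moreover,
\[
 \det(\gamma)^dQ_{j,u}(\gamma)=\langle v,\varphi_0(z_S\gamma x_ju)\rangle.
\]
For the section attached to $\Phi_u$ we have $f_p(\diag(\gamma,1)\xi)=f'_p(\gamma u)$, where
\[
 f'_p(y):=\chi_{s,\pb}(\det y)^{-1}\,\widehat{1_{K_m}}(y^{-1}).
\]
For $\ell\neq p$ put $f'_\ell(y):=f_\ell(\diag(y,1))$, so that $f_\ell(\diag(y,g))=\chi_\ell(\det g)f'_\ell(g^{-1}y)$.

The elements $\gamma x_ju$ run through $G(\A^\infty)/U^pK_m$ exactly once. Also $a+\nu_i=k+\lambda_i$ and $n(a+d)+2\abs\nu=nk+2\abs\lambda$. Therefore \eqref{sum} becomes
\begin{equation}\label{unfold}
 \Omega^{nk+2\abs\lambda}\prod_{i=1}^n\frac{\Gamma(k+\lambda_i-i+1)}{(-2\pi\ri)^{k+\lambda_i-i+1}}\cdot\frac{(a+s)_\nu}{(a)_\nu}\cdot D(s)\int_{G(\A^\infty)}f'(y)\langle v,\varphi_0(z_Sgy)\rangle\,dy,
\end{equation}
where $f':=\otimes_\ell f'_\ell$, and the groups $U_\ell$ and $K_m$ have volume one.

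The integral is a product of local operators applied to $\varphi_0$. At $\ell\in S$ the operator is $\pi_\ell(-1)$, and these cancel $z_S$. The places outside $S\cup\{p\}$ contribute the scalar
\[
 D(s)^{-1}\oL^{S,p}(s+\tfrac{1-n}2,\pi\times\chi),
\]
by the unramified calculation of the doubling method (\cite{GPSR87}, \cite[Section 3]{Li92}). At $p$, after replacing $y$ by $y^{-1}$, the operator is
\[
 \int_{\GL_n(\Q_p)}\widehat{1_{K_m}}(y)\,\chi_\pb(\det y)\abs{\det y}_p^s\,\pi_p(y^{-1})\,dy.
\]
Its matrix coefficients are Godement--Jacquet integrals for $\pi_p^\vee\otimes\chi_\pb$ at $s+\frac{1-n}2$. The Fourier transform of $\widehat{1_{K_m}}$ with respect to $\psi_p^{-1}$ is $1_{K_m}$, so the dual integral is the identity on $\pi_p^{K_m}$. By the functional equation \cite[Theorem 3.3]{GJ72}, the operator acts on $\pi_p^{K_m}$ by
\[
 \gamma(s+\tfrac{1-n}2,\pi_p^\vee\otimes\chi_\pb,\psi_p^{-1})^{-1}.
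\]

By Lemma \ref{fourier}, \eqref{unfold} is entire in $s$. This shows that the quotient in \eqref{value} is holomorphic at the point in question. Setting $s=0$ proves the proposition.
\end{proof}

\subsection{A measure with values in central operators}
Choose an orthonormal basis $\{e_\iota\}$ of the $E$-Banach space $\C_p$, with respect to the lattice $\CO_{\C_p}$.

\begin{thm}\label{operators}
There is a $\C_p$-linear map $\phi\mapsto Z(\phi)$ of norm at most one, from $C(\Gamma,\C_p)$ to the bounded operators on $C(X,\C_p)$, with the following properties.

\noindent (a) If $(\pi,\chi)$ is critical, then $Z(\chi^\flat)$ acts on $\Pi_\pi$ by $\CL(\pi,\chi)$.

\noindent (b) If $\phi$ is $\CO$-valued, then $Z(\phi)=\sum_\iota e_\iota Z_\iota(\phi)$, where the $Z_\iota(\phi)$ are central operators that tend to zero pointwise.
\end{thm}

\begin{proof}
The characters $\chi^\flat$ with $k\geq n$ span a dense subspace of $C(\Gamma,\C_p)$. The spaces $\Pi_\pi$ with $\lambda_n\geq0$ span a dense subspace of $C(X,\C_p)$. All the resulting pairs are critical. By Proposition \ref{doubling} and \eqref{bound}, for all $\phi$ and $\varphi$ the function $\mathcal B(\phi,\varphi,\cdot)$ is a uniform limit of restrictions of continuous functions on $X$. As $G(\A^{\infty p})$ has dense image in $X$, it is the restriction of a unique function $Z(\phi)\varphi\in C(X,\C_p)$. This defines $Z$, and (a) follows from Proposition \ref{doubling}.

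The number $\CL(\pi,\chi)$ depends only on the components of $\pi$ outside $S$. By continuity, every $Z(\phi)$ acts on each $\Pi_\pi$ with $\lambda_n\geq0$ by a scalar with the same property.

Now let $\phi$ be $\CO$-valued. For $\varphi\in\Pi^\circ$ there is a unique expansion $Z(\phi)\varphi=\sum_\iota e_\iota Z_\iota(\phi)\varphi$ whose coefficients lie in $\Pi^\circ$ and tend to zero. Fix $\lambda$ with $\lambda_n\geq0$ and $m\geq1$, and consider the finite-dimensional $E$-vector space $\mathcal V:=\Hom_{K_m}(V_\lambda^\vee,\Pi)$. Group the summands of $\mathcal V\otimes\Qpb$ according to the components of $\pi$ outside $S$. The corresponding projectors are permuted by $\Gal(\Qpb/E)$, so they span $\mathcal A\otimes\Qpb$ for an $E$-subalgebra $\mathcal A\subset\End(\mathcal V)$. Since $Z(\phi)$ acts through $\mathcal A\otimes\C_p$, each $Z_\iota(\phi)$ acts through $\mathcal A$. This proves (b).
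\end{proof}

\section{The ordinary part}\label{sec:ord}

In this section we single out a set of crystalline vectors in $\Pi_P$ that is large enough to detect endomorphisms.

\subsection{Locally algebraic vectors}
Put $K_L:=K\cap L$ and $N_0:=K\cap N$. We use the following facts from \cite{Em10} and \cite[Section 4]{BD20}.
\begin{itemize}
\item[(O1)] On admissible unitary Banach representations, $\Ord_P$ is right adjoint to continuous induction from the opposite parabolic subgroup $\bar P$. An $N_0$-fixed eigenvector for the Hecke operators of $Z_L$ lies in the ordinary part if and only if its eigenvalues are units. The same holds for parabolic subgroups of $L$.
\item[(O2)] As a representation of $K_L$, $\Pi_P^\circ$ is a direct summand of a finite sum of copies of $C(K_L,\CO)$.
\item[(O3)] Let $\mu$ be dominant for $\GL_n$. The locally $V_\mu^N$-algebraic vectors of $\Pi_P$ form the sum of the spaces $\Pi_P\cap\Pi_\pi$ with $\pi_\infty\cong V_\mu$. Each copy of $\pi_p\otimes V_\mu$ contributes the summand of $\big((\pi_p)_N\otimes\delta_P^{-1}\big)\otimes V_\mu^N$ on which $Z_L$ has unit eigenvalues.
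\end{itemize}
Here $(\pi_p)_N$ is the unnormalized Jacquet module. We call the summand in (O3) the ordinary part of $\pi_p\otimes V_\mu$. Let $\Lambda_L$ be the Iwasawa algebra over $\CO$ of a uniform open subgroup of $K_L$. It is a Noetherian domain. By (O2), the dual $M:=\Hom_\CO(\Pi_P^\circ,\CO)$ is a free $\Lambda_L$-module of finite rank.

Let $I_1,I_2,\dots\subset\{1,\dots,n\}$ be the blocks of $P$, in order. We say that a dominant weight $\mu$ is separated if $\mu_1\leq0$, and $\mu_j>\mu_{j+1}$ whenever $j$ and $j+1$ lie in different blocks. If $V_\mu=V_\lambda^\vee$, the first condition says that $\lambda_n\geq0$.

Let $\mu$ be separated. Let $\sigma$ be an irreducible subquotient of the unnormalized induction of an unramified character $\vartheta_1\otimes\dots\otimes\vartheta_n$ from the lower triangular Borel subgroup of $L$. To $\tau:=\sigma\otimes V_\mu^N$ we attach the numbers
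\[
 h_j:=\mu_j+1-j,\qquad\alpha_j:=p^{j-1}\vartheta_j(p),\qquad s_j:=-v_p(\alpha_j)\qquad(1\leq j\leq n).
\]
Suppose that $\tau$ embeds into $\Pi_P$. Then for every block $I$,
\begin{equation}\label{slopes}
 \sum_{j\in I}s_j=\sum_{j\in I}h_j,\qquad\text{and}\qquad\min_{l\in I}h_l\leq s_j\leq\max_{l\in I}h_l\quad\text{for all }j\in I.
\end{equation}
Indeed, the equality says that the central character is unitary. Let $I=\{j,j+1\}$. If $\alpha_j/\alpha_{j+1}=p^{\pm1}$, the inequalities follow from the equality. Otherwise the $I$-component of $\sigma$ is a full principal series. Then $p^{h_j}\alpha_j$ and $p^{h_j}\alpha_{j+1}$ are both eigenvalues of the $U_p$-operator of this block on highest weight vectors, and so are integral.

\begin{lem}\label{irreducible}
Let $\pi_\infty\cong V_\mu$ with $\mu$ separated. Assume that the ordinary part of $\pi_p\otimes V_\mu$ contains the representation $V_\mu^N$ of $K_L$. Then this ordinary part equals $\sigma\otimes V_\mu^N$ for an irreducible spherical representation $\sigma$, and $\pi_p$ is the smooth induction of $\sigma$ from $\bar P$.
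\end{lem}

\begin{proof}
By the assumption, the cuspidal support of $\pi_p$ is unramified. Let $\sigma\otimes V_\mu^N$ be an irreducible subrepresentation of the ordinary part. By the second adjointness theorem, $\pi_p$ is a quotient of the induction of $\sigma$ from $\bar P$. By \eqref{slopes} and the separation of $\mu$, numbers $s_j$ from different blocks differ by at least two. Hence the induced representation is irreducible, and equals $\pi_p$.

By the geometric lemma, every other constituent of the Jacquet module distributes the $\alpha_j$ among the blocks in a different way. At the first block where the distribution differs, the sum of the $s_j$ is strictly smaller, so the central character is not unitary. Hence the ordinary part is $\sigma\otimes V_\mu^N$, and $\sigma$ is spherical.
\end{proof}

\subsection{Good pairs}

\begin{dfn}
A representation $\tau=\sigma\otimes V_\mu^N$ as above is said to be good if $\sigma$ is a full irreducible principal series, and the inequalities in \eqref{slopes} are strict for all blocks of size two. A good pair $(x,\tau)$ consists of a continuous homomorphism $x:\T\to\Qpb$ and a good $\tau$ that embeds into the eigenspace $\Pi_P[x]$.
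\end{dfn}

\begin{prp}\label{density}
Let $z\in\End_L(\Pi_P^\circ)$. If $z$ kills $\Hom_L(\tau,\Pi_P[x])$ for all good pairs $(x,\tau)$, then $z=0$.
\end{prp}

\begin{proof}
Polynomial functions are dense in $C(K_L,E)$. Write $\det_i$ for the determinant of the $i$-th block. The functions $\prod_i\det_i^{-i(p-1)p^m}$ tend uniformly to $1$. For $m$ large, the product of such a function with a given polynomial only involves separated weights. So by (O2), the images of the $K_L$-maps $V_\mu^N\to\Pi_P$ with $\mu$ separated span a dense subspace. By (O3) and Lemma \ref{irreducible}, this subspace lies in a sum of irreducible representations $\tau=\sigma\otimes V_\mu^N$ with $\sigma$ spherical, on each of which $\T$ acts by a character.

Suppose that such a $\tau$ is not good. Then there is a block $I$ of size two for which one of the following holds.
\begin{itemize}
\item The $I$-component of $\sigma$ is a character. Then the $I$-component of $\tau$ is finite-dimensional and has an invariant norm. So $\tau$ lies in the space $\Pi_I'$ of vectors fixed by the subgroup $\SL_2(\Q_p)$ of this block.
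\item The $U_p$-operator of the block has a unit eigenvalue on $\tau$. Let $B_I\subset L$ be the parabolic subgroup that is upper triangular in the block $I$ and is the full group in the other blocks. By (O1), $\tau$ meets the image $\Pi_I''$ of the adjunction map
\[
 \Ind_{\bar B_I}^L\Ord_{B_I}(\Pi_P)\to\Pi_P,
\]
and hence lies in it.
\end{itemize}
Both conclusions hold for every copy of $\tau$ in $\Pi_P$. As $z$ kills the good summands, its image is contained in the closed subspace $\Pi':=\sum_I(\Pi_I'+\Pi_I'')$.

The dual of $\Pi_I'$ is a torsion $\Lambda_L$-module, because a normal subgroup of positive dimension acts trivially on it. The representation $\Ord_{B_I}(\Pi_P)$ is admissible for a group of dimension $\dim L-2$, and $\bar B_I\backslash L$ has dimension one. So in the reduction of the induced representation modulo $p$, the invariants under $K_m\cap L$ have length $O(p^{m(\dim L-1)})$. Thus the dual of $\Pi_I''$ is torsion as well. The endomorphism of $M[1/p]$ dual to $z$ therefore factors through a torsion module. Since $M$ is free, it is zero.
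\end{proof}

\subsection{Galois representations}\label{sec:galois}
Class field theory is normalized so that uniformizers correspond to geometric Frobenius elements, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $1$. By base change \cite{Shin14} and \cite[Theorem 3.2.3]{CH13}, every $\pi$ has a continuous semisimple representation $\rho_\pi:\Gal_F\to\GL_n(\Qpb)$, unramified outside $S\cup\{p\}$, with the following properties.
\begin{itemize}
\item At a split prime outside $S\cup\{p\}$, the coefficients of the characteristic polynomial of Frobenius are the eigenvalues on $\pi$ of fixed $p$-integral Hecke operators.
\item Suppose that $\pi_\infty\cong V_\mu$ and that $\pi_p$ is induced from the unramified character $\vartheta_1\otimes\dots\otimes\vartheta_n$ of the lower triangular Borel subgroup. Then $\rho_\pi$ is crystalline at $\p$, with Hodge--Tate weights $h_j$ and Frobenius eigenvalues $\alpha_j$.
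\end{itemize}

For a good pair $(x,\tau)$, let $\rho_i(\tau)$ be the crystalline representation of $\Gal_{\Q_p}$ with Hodge--Tate weights $h_j$ and Frobenius eigenvalues $\alpha_j$, for $j\in I_i$. It is irreducible and is determined by these data. In dimension two this follows from the strict inequalities in \eqref{slopes}.

\begin{lem}\label{galois}
For each $g\in\Gal_{F_\p}$ there is a monic polynomial $\mathcal D(g)\in\T[Y]$ such that, for all good pairs $(x,\tau)$,
\[
 x(\mathcal D(g))=\prod_i\det\big(Y-\rho_i(\tau)(g)\big).
\]
\end{lem}

\begin{proof}
By (O3) and Lemma \ref{irreducible}, each good pair comes from some $\pi$ with $\pi_p$ an unramified principal series. By Proposition \ref{density}, the good pairs embed the compact ring $\T$ as a closed subring of a product of copies of $\Qpb$. Frobenius elements at split primes are dense. Hence for every $g\in\Gal_F$, the polynomials $\det(Y-\rho_\pi(g))$ are the specializations of a single element of $\T[Y]$.

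In the filtered Frobenius module of $\rho_\pi$ at $\p$, consider the sum of the generalized eigenspaces for the $\alpha_j$ with $j\in I_1\cup\dots\cup I_i$. By \eqref{slopes}, its Newton number is $-\sum h_j$, summed over the same $j$. This is the least possible Hodge number of a subspace of its dimension. By weak admissibility the two numbers agree. So $\rho_\pi|_{\Gal_{F_\p}}$ has a filtration with graded pieces $\rho_i(\tau)$.
\end{proof}

\section{Central operators and the Hecke algebra}\label{sec:center}

Let $\CZ\subset\End_L(\Pi_P^\circ)$ be the set of endomorphisms that act by a scalar on $\Hom_L(\tau,\Pi_P[x])$ for every good pair $(x,\tau)$. It is a closed subring containing $\T$. Each good pair defines a homomorphism
\[
 y_{x,\tau}:\CZ\to\Qpb
\]
extending $x$. By Proposition \ref{density}, these homomorphisms are jointly injective. Thus $\CZ$ is commutative, reduced and flat over $\CO$, and the points $y_{x,\tau}$ are Zariski dense in $\Spec\CZ$.

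By (O3) and Lemma \ref{irreducible}, a good pair determines the components outside $S$ of every $\pi$ that contributes to it. Hence $\CZ$ contains the restrictions of all central operators. In this section we show that $\CZ$ is finite and birational over $\T$.

\subsection{Pa\v sk\=unas' theory}
Fix a character $\zeta:Z_L\to\CO^\times$. The category of locally admissible smooth representations of $L$ on torsion $\CO$-modules with central character $\zeta$ is a product of indecomposable subcategories. To avoid a clash with the blocks of $P$, we call these its components. We only consider components whose irreducible objects are absolutely irreducible. The following results are in \cite{Pa13,PT21} for $\GL_2(\Q_p)$. The passage to products is in \cite[Appendix B]{GN22} and \cite[Section 3]{Pan22}.
\begin{itemize}
\item[(P1)] A component $\mathfrak B$ is determined by an $r$-tuple of semisimple two-dimensional residual representations of $\Gal_{\Q_p}$. Let $R_{\mathfrak B}$ be the completed tensor product of their universal pseudodeformation rings with fixed determinant. It is Noetherian and acts functorially on $\mathfrak B$. Each factor acts through the center of the category of the corresponding copy of $\GL_2(\Q_p)$.
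\item[(P2)] There is an exact, faithful, $R_{\mathfrak B}$-linear contravariant functor $\mathsf m$ from $\mathfrak B$ to compact $R_{\mathfrak B}$-modules. It takes admissible representations to finitely generated modules.
\item[(P3)] Let $y:R_{\mathfrak B}\to E$ be a point whose $r$ pseudocharacters are absolutely irreducible. There is an irreducible Banach representation $B_y$ with the following property. Every admissible unitary Banach representation in $\mathfrak B$ on which $R_{\mathfrak B}$ acts through $y$ has finite length, and all its factors are isomorphic to $B_y$.
\end{itemize}
The functor $\mathsf m$ is the space of maps from a projective generator to the Pontryagin dual. The endomorphism ring of this generator is the completed tensor product of the rings for the factors. Statement (P3) says that its fiber at $y$ has a unique simple module, a property that passes from the factors to the product.

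We normalize the pseudocharacters so that the induction of $\delta_1\otimes\delta_2$ from the lower triangular Borel subgroup of $\GL_2(\Q_p)$ corresponds to $\delta_1+\delta_2\epsilon^{-1}$. This is compatible with twisting, and the determinant is $\epsilon^{-1}$ times the central character. Let $t_i$ be the number of indices that precede the block $I_i$. We also need the theorem of Berger and Breuil \cite{BB10}, completed in \cite{Pa09} for equal Frobenius eigenvalues.
\begin{itemize}
\item[(P4)] Let $(x,\tau)$ be a good pair and $I_i$ a block of size two. The universal unitary completion of the $I_i$-component of $\tau$ is admissible and absolutely irreducible. Its pseudocharacter is that of $\rho_i(\tau)\otimes\epsilon^{t_i}$.
\end{itemize}

\subsection{Finiteness}\label{sec:finite}
The center does not act on $\Pi_P$ by a character, so we first twist the action. The profinite ring $\T$ is a product of local rings. There are finitely many factors because $M$ has finite rank. We treat one factor at a time, and so we assume that $\T$ is local with maximal ideal $\m$, and has the same residue field as $\CO$.

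Write the character $Z_L\to\T^\times$ as $\zeta\zeta_1$, where $\zeta$ is the Teichm\"uller lift of its reduction. Since $p$ is odd, $\zeta_1$ extends uniquely to a character $\theta:L\to1+\m$. Let $\Lambda_Z$ be the completed group algebra of the pro-$p$ completion of $Z_L$. It is a local Noetherian ring, with maximal ideal $\m_Z$, and $\zeta_1$ maps it to $\T$.

Let $L$ act on
\[
 \mathcal M:=\Pi_P/\Pi_P^\circ
\]
through the operators $\theta(g)^{-1}g$. This action has central character $\zeta$. The module $\mathcal M$ is the union of the submodules killed by open ideals of $\T$. On each of them the new and old actions agree on an open subgroup. Hence $\mathcal M$ is smooth and locally admissible, and $\mathcal M[\m_Z]$ is admissible.

Every component $\mathfrak B$ that occurs in $\mathcal M$ occurs in $\mathcal M[\m_Z]$. So only finitely many occur, and since $E$ is large they are of the kind considered above. Put
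\[
 R:=\prod_{\mathfrak B}R_{\mathfrak B}\,\widehat\otimes_\CO\,\Lambda_Z.
\]
By (P2) and the topological Nakayama lemma, $\mathsf m(\mathcal M)$ is a finitely generated $R$-module.

The action of $R$ commutes with $\T$ by functoriality, and hence with the original action of $L$. On $\Pi_P[x]$ the twist is the unitary character $x\circ\theta$. Each map from a component of a good $\tau$ to $\Pi_P[x]$ extends to its universal unitary completion. So by (P1) and (P4), $R$ acts by scalars on $\Hom_L(\tau,\Pi_P[x])$. We thus get a homomorphism $R\to\CZ$.

For a block $I_i$ of size two, take the universal pseudocharacter of this block and twist it by $\theta_i\epsilon^{-t_i}$, where $\theta=\prod_i\theta_i\circ\det_i$. For a block $I_i$ of size one, take the character $\Q_p^\times\to\T^\times$ of this block and twist it by $\epsilon^{-t_i}$. In both cases write $\mathcal D_i(g)\in\CZ[Y]$ for the characteristic polynomial of $g\in\Gal_{\Q_p}$. Its constant term lies in $\T$. By (P4),
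\begin{equation}\label{local}
 y_{x,\tau}(\mathcal D_i(g))=\det\big(Y-\rho_i(\tau)(g)\big).
\end{equation}
Comparing with Lemma \ref{galois}, we obtain the identity
\begin{equation}\label{product}
 \prod_i\mathcal D_i(g)=\mathcal D(g)\qquad\text{in }\CZ[Y].
\end{equation}

\begin{prp}\label{finite}
The ring $\CZ$ is finite over $\T$, and both rings are Noetherian.
\end{prp}

\begin{proof}
The ring $\CZ$ acts faithfully and $R$-linearly on the finitely generated $R$-module $\mathsf m(\mathcal M)$. So $\CZ$ is finite over $R$, and is Noetherian.

By \eqref{product}, each $\mathcal D_i(g)$ is a monic factor of a monic polynomial over $\T$. Its coefficients are therefore integral over $\T$. Each pseudodeformation ring is topologically generated by finitely many traces. Adjoin to $\T$ the corresponding coefficients of the $\mathcal D_i(g)$, together with the idempotents of $R$. The resulting subring of $\CZ$ is finite over $\T$, hence closed, and hence contains the image of $R$. So $\CZ$ is finite over $\T$. By the Eakin--Nagata theorem, $\T$ is Noetherian.
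\end{proof}

\subsection{The fibers over good points}
Finiteness alone would only make the L-values into a multivalued function on $\Spec\T$. The next lemma rules out further branches.

\begin{lem}\label{fiber}
Let $(x,\tau)$ be a good pair. Then $y_{x,\tau}$ is the only homomorphism $\CZ\to\Qpb$ that extends $x$.
\end{lem}

\begin{proof}
Let $y$ be an extension of $x$, and put $y_0:=y_{x,\tau}$. After a finite extension of scalars, we may assume that $y$, $y_0$ and $\tau$ are defined over $E$.

The $\CZ$-module $\mathsf m(\mathcal M)$ is faithful and finitely generated, so its fiber at $y$ is nonzero. By (P2), $\mathcal M[\ker y]$ is not killed by any power of $p$. Its dual is a finitely generated $\Lambda_L$-module, which is therefore not $\CO$-torsion. Hence $\Pi_P[y]\neq0$.

Let $\rho_i'$ be the semisimple representation of $\Gal_{\Q_p}$ with characteristic polynomials $y(\mathcal D_i(g))$. The polynomials $\mathcal D(g)$ and the constant terms of the $\mathcal D_i(g)$ are defined over $\T$. So \eqref{local} and \eqref{product} give
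\[
 \bigoplus_i\rho_i'\cong\bigoplus_i\rho_i(\tau)\qquad\text{and}\qquad\det\rho_i'=\det\rho_i(\tau).
\]
In particular $\rho_i'=\rho_i(\tau)$ for the blocks of size one. For the blocks of size two, the $\rho_i(\tau)$ are irreducible, so the $\rho_i'$ are a permutation of them. Their determinants have the Hodge--Tate weights $\sum_{j\in I_i}h_j$, which are distinct. The permutation is therefore trivial. Thus $y$ and $y_0$ agree on $R$.

We now apply (P3), after undoing the twist by $x\circ\theta$. Both $\Pi_P[y]$ and $\Pi_P[y_0]$ have finite length, and all their factors are isomorphic to the same irreducible Banach representation $B$. The irreducible representation $\tau$ embeds into $\Pi_P[y_0]$, and hence into one of its factors. So $\tau$ embeds into $B$. The nonzero space $\Pi_P[y]$ contains a copy of $B$. Therefore
\[
 0\neq\Hom_L(\tau,\Pi_P[y])\subset\Hom_L(\tau,\Pi_P[x]).
\]
The ring $\CZ$ acts on the first space through $y$ and on the second through $y_0$. Hence $y=y_0$.
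\end{proof}

\begin{thm}\label{thm:center}
The ring $\CZ$ is finite over $\T$, and embeds into $\widetilde\T$ as a $\T$-algebra. It contains the restrictions to $\Pi_P^\circ$ of all central operators.
\end{thm}

\begin{proof}
Only the embedding remains to be proved. The map
\[
 \Spec\CZ[1/p]\to\Spec\T[1/p]
\]
is a finite surjection of reduced Noetherian schemes of characteristic zero. The points $y_{x,\tau}$ are dense in the source. By Lemma \ref{fiber}, each of them is alone in its geometric fiber.

Let $C$ be an irreducible component of the target, and $C_1$ a component of the source that maps onto $C$. Let $C_2$ be any component of the source that maps into $C$. Choose a point $y_{x,\tau}$ that lies on $C_2$ and on no other component. Its fiber meets $C_1$, so $C_2=C_1$. Thus the components of the source and of the target correspond bijectively.

The map $C_1\to C$ is finite \'etale over a dense open subset of $C$. The preimage of this subset contains a point $y_{x,\tau}$, so the degree is one. Hence $\CZ$ and $\T$ have the same total ring of fractions. As $\CZ$ is integral over $\T$, it lies in $\widetilde\T$.
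\end{proof}

\subsection{The dimension}
The following bound is not needed for the construction, but it measures the size of the families. The argument is that of \cite[Section 3]{Pan22}; see also \cite[Section 7]{BD20}.

\begin{prp}\label{dimension}
Every irreducible component of $\Spec\T$ has Krull dimension at least $1+n+r$.
\end{prp}

\begin{proof}
Let $\mathfrak q$ be a minimal prime of $\T$. As $\T$ is reduced and acts faithfully on $M$, the submodule $M[\mathfrak q]$ is nonzero. It is torsion free over $\Lambda_L$, so its dimension is $1+\dim L=1+n+2r$.

Divide it successively by a system of parameters of $\T/\mathfrak q$. Each step lowers the dimension by at most one (\cite[Appendix A]{GN22}). The final quotient is dual to a subquotient of $\mathcal M$ that is killed by an open ideal of $\T$. Since $\mathsf m(\mathcal M)$ is finitely generated over $\T$, (P2) shows that this subquotient has finite length. Irreducible representations of $\GL_2(\Q_p)$ in characteristic $p$ have dimension at most one, so the final quotient has dimension at most $r$ (\cite[Appendix B]{GN22}). Hence $\dim\T/\mathfrak q\geq1+n+r$.
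\end{proof}

\section{$p$-adic L-functions}\label{sec:final}

We can now put the two halves together and prove Theorem \ref{main0}.

\begin{thm}\label{thm:main}
There is an element $\mathscr L\in\Lambda(\widetilde\T)$ such that for every classical point $(\pi,x)$ with $\lambda_n\geq0$, some point $\tilde x$ of $\widetilde\T$ above $x$ satisfies
\[
 \mathscr L(\tilde x,\chi^\flat)=\CL(\pi,\chi)
\]
whenever $(\pi,\chi)$ is critical.
\end{thm}

\begin{proof}
The ring $\T$ is a finite product of reduced complete local Noetherian rings, so $\widetilde\T$ is finite over it. Let $\phi\in C(\Gamma,\CO)$. By Theorems \ref{operators} and \ref{thm:center}, the operators $Z_\iota(\phi)$ restrict to elements of $\CZ\subset\widetilde\T$ that tend to zero. So
\[
 \mathscr L(\phi):=\sum_\iota Z_\iota(\phi)|_{\Pi_P^\circ}\otimes e_\iota
\]
converges in $\varprojlim\,(\widetilde\T/\mathfrak a)\otimes_\CO\CO_{\C_p}$. It is $\CO$-linear in $\phi$, and hence defines an element $\mathscr L\in\Lambda(\widetilde\T)$.

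Let $\varphi\in\Pi_P\cap\Pi_\pi$ be an eigenvector with system of eigenvalues $x$. Central operators act on $\Pi_\pi$ by scalars. So the $\T$-subalgebra of $\CZ$ that they generate acts on $\varphi$ by a character. As $\widetilde\T$ is integral over this subalgebra, the character extends to a point $\tilde x$ of $\widetilde\T$. By construction,
\[
 Z(\phi)\varphi=\mathscr L(\tilde x,\phi)\,\varphi
\]
for all $\phi\in C(\Gamma,\CO)$. By linearity and continuity this holds for all $\phi\in C(\Gamma,\C_p)$. We conclude by taking $\phi=\chi^\flat$ and applying Theorem \ref{operators} (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{congruence}]
Choose a non-zero-divisor $c\in\T$ with $c\,\widetilde\T\subset\T$. Then $c\mathscr L\in\Lambda(\T)$, and its value at $(x,\chi^\flat)$ is $x(c)\CL(\pi,\chi)$. Write $\delta$ for the supremum in the statement. We have
\[
 \abs{x(c)\CL(\pi,\chi)-x'(c)\CL(\pi',\chi)}_p\leq\delta.
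\]
Since $\abs{x(c)-x'(c)}_p\leq\delta$ and $\abs{\CL(\pi',\chi)}_p\leq1$, the corollary follows.
\end{proof}

\end{document}
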